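\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NL}{\mathrm{NL}}
\newcommand{\Core}{\mathrm{Core}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}

\title{Homeomorphism type of non-Archimedean links in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
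\keywords{Normalized non-Archimedean link, Berkovich space, dual complex, Wa\.zewski dendrite, simple homotopy}
\subjclass[2020]{14B05, 14G22, 57Q10}

\begin{document}

\begin{abstract}
Let $(X,x)$ be an isolated normal singularity of dimension $n+1$ over a countable algebraically closed field $k$ of characteristic zero. We show that its normalized non-Archimedean link is homeomorphic to an explicit space built from the dual complex of a resolution. The same holds for the Berkovich space of a smooth projective variety over $k(\!(t)\!)$. These spaces depend only on the dual complex up to collapses and expansions of dimension at most $n$. Conversely, they determine its simple homotopy type and its top-dimensional core. This classifies the links of threefold singularities, in any characteristic, and those with empty core when $n\geq4$. In particular, isolated log terminal singularities have the link of a regular point, and birational smooth projective varieties have homeomorphic Berkovich spaces.
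\end{abstract}

\maketitle

\section{Introduction}

Let $x$ be a closed point of an algebraic variety $X$ of dimension $d\geq2$ over an algebraically closed field $k$. The normalized non-Archimedean link $\NL(X,x)$ is the compact space of real semivaluations of $\mathcal O_{X,x}$ centered at $x$, the trivial one excepted, taken up to scaling \cite{Fan}. We want to know which features of the singularity are recorded by its topology.

De Felipe \cite{dF} settled this for normal surfaces: two links over $k$ are homeomorphic exactly when the dual graphs of good resolutions have homeomorphic cores. She also proved that at a regular point the link depends only on $k$ and $d$. For curves over a separable non-Archimedean field with dense value group, Hrushovski, Loeser and Poonen \cite{HLP} found the homeomorphism type of the Berkovich space; the projective line gives the Wa\.zewski dendrite. Both classifications rest on the theory of trees. In higher dimension the homotopy type is understood \cite{Ber,Thu,HL}, and the simple homotopy type of the dual complex is known to be independent of the resolution \cite{St,Pay}. We know of no earlier determination of the homeomorphism type.

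We give one in every dimension when $k$ is countable, which is the case where the link is metrizable. Let $P$ be a compact rational polyhedron of dimension at most $n$. A \emph{fin} on $P$ is the region under the graph of a nonnegative rational piecewise linear function, defined on a subpolyhedron of dimension at most $n-1$. Attach fins to $P$ one after another, so that every fin which is possible at some stage gets attached infinitely often. We call $W_n(P)$ the projective limit under the vertical projections, and write $W_n$ when $P$ is a point. The space $W_1$ is the Wa\.zewski dendrite.

Suppose that $x$ is a normal point and that $X\setminus\{x\}$ is smooth. A \emph{good resolution} is a projective resolution of $X$, isomorphic over $X\setminus\{x\}$, whose fiber over $x$ is supported on a simple normal crossings (snc) divisor. The dual complex of this divisor embeds in $\NL(X,x)$.

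\begin{thmA}
Let $k$ be a countable algebraically closed field and let $n\geq1$.
\begin{enumerate}[(1)]
\item Let $(X,x)$ be as above, of dimension $d=n+1$, and let $\Delta$ be the dual complex of a good resolution. If $\operatorname{char}k=0$ or $d\leq3$, then $\NL(X,x)$ is homeomorphic to $W_n(\Delta)$.
\item Let $V$ be a smooth connected projective variety of dimension $n$ over $k(\!(t)\!)$, and let $\Delta$ be the dual complex of a projective snc model over $k[[t]]$. If $\operatorname{char}k=0$, then $V^{\an}$ is homeomorphic to $W_n(\Delta)$.
\end{enumerate}
In both cases the homeomorphism can be chosen to be the identity on $\Delta$.
\end{thmA}

Thus the topology forgets the ground field and the geometry of the exceptional divisors. Here are some consequences.

\begin{coro}[Corollaries \ref{standard} and \ref{birational}]
Let $k$ be countable, algebraically closed and of characteristic zero. The link of an isolated log terminal singularity of dimension $n+1$ is homeomorphic to $W_n$. So is the Berkovich space of a smooth connected projective $n$-fold over $k(\!(t)\!)$ with good reduction. Birational smooth projective varieties over $k(\!(t)\!)$ have homeomorphic Berkovich spaces.
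\end{coro}

We turn to the classification. Two polyhedra are \emph{$n$-equivalent} if they are joined by a chain of piecewise linear (PL) homeomorphisms, elementary collapses and elementary expansions, all polyhedra in the chain having dimension at most $n$. The \emph{core} of $P$ is the largest union of $n$-simplices of $P$ having no free face. It depends on $n$, and it is empty if $\dim P<n$. For $n=1$ both notions are those of \cite{dF}.

\begin{thmB}
Let $(X,x)$ and $(Y,y)$ be as in Theorem A, of the same dimension $d=n+1$, over possibly different fields. Let $\Delta$ and $\Delta'$ be dual complexes of good resolutions. Consider the following statements:
\begin{enumerate}[(1)]
\item The complexes $\Delta$ and $\Delta'$ are $n$-equivalent.
\item The spaces $\NL(X,x)$ and $\NL(Y,y)$ are homeomorphic.
\item Some simple homotopy equivalence $\Delta\to\Delta'$ restricts to a homeomorphism $\Core(\Delta)\to\Core(\Delta')$.
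\end{enumerate}
Then $(1)\Rightarrow(2)\Rightarrow(3)$. The three statements are equivalent if $d\leq3$, and also if $d\geq5$ and $\Core(\Delta)$ is empty. For $d=3$ they hold exactly when the cores are homeomorphic and $\chi(\Delta)=\chi(\Delta')$.

For $d\geq5$ and arbitrary cores, $(3)$ implies $(1)$ when the homeomorphism of cores is PL, and $(2)$ implies $(1)$ if the PL Poincar\'e conjecture holds in dimension four.
\end{thmB}

The same statement holds for the spaces $V^{\an}$. We also show that the link is self-homeomorphic if and only if the core is empty (Corollary \ref{self}). Self-similarity of spaces of valuations was studied in \cite{dF} and, for links of surfaces with their analytic structure, in \cite{FFR}.

Theorem A comes from two observations. The map of dual complexes induced by a blowing-up is a uniform limit of compositions of projections of fins. Conversely, any fin can be produced by blowing up strata and general hyperplane sections of exceptional components. An approximate back-and-forth argument then gives the homeomorphism. Arguments of that kind go back to Brown \cite{Br} and Mioduszewski \cite{Mi} and have been systematized by Kubi\'s \cite{Ku}; see \cite{CK} for dendrites. Theorem B is a finite-dimensional counterpart of the classification of Hilbert cube manifolds by Chapman and West \cite{Ch}, which we use, together with Wall's work on formal deformations \cite{Wa}.

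For $d=4$, Theorem A identifies the link, but the converse implications of Theorem B remain open (Remark \ref{AC}). We claim nothing about uncountable fields or about Riemann--Zariski spaces.

Section \ref{valuations} collects the facts on skeleta that we need. Section \ref{tools} is topological: it characterizes $W_n(P)$ and studies $n$-equivalence. Theorem A is proved in Section \ref{homeotype} and Theorem B in Section \ref{classification}.

We fix $n\geq1$. Polyhedra are compact and of dimension at most $n$. Subdivisions, subpolyhedra and PL maps are rational. This does not affect PL classification, since a linear subdivision becomes rational after a small move of its vertices inside their carriers. We write $\dist$ for the uniform distance between maps, for some fixed metric on the target.

\section{Spaces of valuations}\label{valuations}

\subsection{Skeleta}

We treat the two parts of Theorem A together. Let $R$ be $\mathcal O_{X,x}$ or $k[[t]]$, and let $\X_0$ be the good resolution localized at $x$, or the given model of $V$. It is regular of dimension $n+1$ and projective over $R$. Its reduced closed fiber $D_0$ is a connected snc divisor. Let $Z$ be $\NL(X,x)$ or $V^{\an}$. A point of $Z$ is a class of proportional real semivaluations $\nu$, trivial on $k$ and centered on $D_0$, with $0<\nu(D_0)<\infty$. We normalize by $\nu(D_0)=1$.

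A blowing-up is \emph{admissible} if its center is smooth, connected, of codimension at least two, contained in the reduced closed fiber, and has simple normal crossings with it. A \emph{modification} is a scheme $\X$ obtained from $\X_0$ by finitely many admissible blowing-ups. We write $D=\sum E_i$ for its reduced closed fiber and $\sum b_iE_i$ for the pull-back of $D_0$. A \emph{stratum} is a connected component $S$ of an intersection $E_I=\bigcap_{i\in I}E_i$. The dual complex $\Delta_\X$ has one simplex
\[
\sigma_S=\Big\{w\in\mathbf R_{\geq0}^I\;:\;\sum b_iw_i=1\Big\}
\]
for each stratum, and $\dim S+\dim\sigma_S=n$.

We use the following standard facts \cite{Thu,JM,BFJ,Fan}. The space $Z$ is compact and Hausdorff. The functions $\nu\mapsto\nu(\mathfrak a)$, where $\mathfrak a$ is a coherent ideal cosupported in $D_0$, are continuous and separate points. Monomial valuations embed $\Delta_\X$ in $Z$. Finally, there is a continuous retraction
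\[
r_\X:Z\to\Delta_\X,\qquad r_\X(\nu)=(\nu(E_i))_{i\in I}\in\sigma_S,
\]
where $S$ is the smallest stratum containing the center of $\nu$.

Since $k$ is countable, there are only countably many ideals $\mathfrak a$ as above. Hence $Z$ is metrizable, and we fix a metric on it.

\begin{lemma}\label{small}
For any modification $\X$ and any $\eps>0$, there is a sequence of admissible blowing-ups $\X'\to\X$ such that the fibers of $r_{\X'}$ have diameter less than $\eps$.
\end{lemma}

\begin{proof}
By compactness, finitely many functions $\nu(\mathfrak a_1),\dots,\nu(\mathfrak a_m)$ separate all pairs of points at distance at least $\eps$. The product of the $\mathfrak a_l$ becomes invertible after a sequence of admissible blowing-ups. In characteristic zero this is the principalization theorem \cite{Hi,Te}. For $d=2$ it is classical. For $d=3$ it is \cite[Theorem 1.3]{Cu}, whose proof uses centers having normal crossings with the total transforms of a prescribed snc divisor (see Section 2 there).

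Each $\mathfrak a_l$ is then the ideal of a divisor supported on the closed fiber. So $\nu(\mathfrak a_l)$ depends only on $r_{\X'}(\nu)$.
\end{proof}

\subsection{The effect of a blowing-up}

Let $\X'\to\X$ be an admissible blowing-up with center $L$ and exceptional divisor $F$. Put $\Delta=\Delta_\X$ and $\Delta'=\Delta_{\X'}$, and let $v_F$ be the vertex of $F$. Let $I=\{i:L\subseteq E_i\}$, and let $\sigma$ be the simplex of the component of $E_I$ containing $L$.

A \emph{stratum of $L$} is $L$ itself or a connected component $T$ of some $L\cap E_J$ with $J\cap I=\emptyset$. The inverse image of $T$ in $F$ is a stratum of $\X'$, whose simplex we call $\omega_T$. It has $v_F$ as a vertex. The next lemma is well known, see \cite{St} and \cite[Section 2]{dFKX}.

\begin{lemma}\label{blowup}
We have $\Delta\subseteq\Delta'$. The restriction $p:\Delta'\to\Delta$ of $r_\X$ is affine on simplices, $r_\X=p\circ r_{\X'}$, and $p(v_F)$ is a rational point of $\sigma$. Moreover:
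\begin{enumerate}[(a)]
\item If $L$ is a stratum of $\X$, then $\Delta'$ is a star subdivision of $\Delta$ and $p$ is the identity.
\item Otherwise, $\Delta'$ is obtained from $\Delta$ by attaching a simplex $\gamma_T=\sigma*\omega_T$ along $\sigma*\partial\omega_T$ for each stratum $T$ of $L$. This can be done in any order in which $T$ comes after the strata of $L$ strictly containing it. The face of $\gamma_T$ opposite to $v_F$ is the simplex of the smallest stratum of $\X$ containing $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally $L$ is defined by the equations of the $E_i$, $i\in I$, and by $c\geq0$ further coordinates transverse to all strata. Denote strict transforms by primes. Then $\nu(E_i)=\nu(E_i')+\nu(F)$ for $i\in I$, and $\nu(E_j)=\nu(E'_j)$ for $j\notin I$. This gives the assertions on $p$, and (a) is the case $c=0$.

If $c>0$, no stratum of $\X$ lies in $L$, so the strata of $\X'$ not contained in $F$ are the strict transforms of those of $\X$. The divisor $F$ is a projective bundle over $L$ of relative dimension $|I|+c-1$. The $E_i'$ with $i\in I$ cut independent hyperplane subbundles on it, and the other $E'_j$ cut the inverse images of the $L\cap E_j$. So the strata inside $F$ are indexed by the pairs $(I',T)$, where $I'$ is any subset of $I$ and $T$ is a stratum of $L$. Their simplices are the faces of $\gamma_T$ containing $\omega_T$, which proves (b).
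\end{proof}

\begin{lemma}\label{subdivide}
Let $\varphi$ be a PL function on a subpolyhedron $B$ of $\Delta_\X$. After finitely many blowing-ups of strata, the dual complex is simplicial, $B$ is a subcomplex, and $\varphi$ is affine on its simplices.
\end{lemma}

\begin{proof}
By \cite[Theorem 2.4]{DP}, any rational subdivision of a smooth fan is refined by an iterated star subdivision of that fan, corresponding to blowing-ups of strata. Apply this successively to the cones over the simplices of $\Delta_\X$. Finish with a barycentric subdivision, which is also given by blowing-ups of strata.
\end{proof}

\section{Polyhedral tools}\label{tools}

\subsection{Fins}

Let $P$ be a polyhedron, $B\subseteq P$ a subpolyhedron with $\dim B\leq n-1$, and $\varphi:B\to[0,\infty)$ a PL function. Put
\[
P(B,\varphi)=(P\times\{0\})\cup\{(b,s):b\in B,\ 0\leq s\leq\varphi(b)\}.
\]
We identify $P$ with $P\times\{0\}$ and denote by $\mathrm{pr}:P(B,\varphi)\to P$ the projection. The graph of $\varphi$ is the \emph{roof} of the fin. Multiplying $\varphi$ by a positive rational number does not change $P(B,\varphi)$, up to a PL homeomorphism commuting with $\mathrm{pr}$.

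\begin{definition}
A retraction $q:Q\to P$ onto a subpolyhedron is a \emph{fin retraction} if there is a chain $P=P_0\subseteq\dots\subseteq P_m=Q$, with each $P_{i+1}$ PL homeomorphic relative to $P_i$ to some $P_i(B_i,\varphi_i)$, such that $q$ is the composition of the projections.
\end{definition}

Let $q:Q\to P$ be a fin retraction and let $B\subseteq P$. Extending $q$ by the identity of the new fin, we get a fin retraction
\begin{equation}\label{plus}
q^+:Q(B,\varphi)\to P(B,\varphi),\qquad \mathrm{pr}\circ q^+=q\circ\mathrm{pr}.
\end{equation}

\begin{lemma}\label{simplex}
Let $Q=P\cup\gamma$, where $\gamma=\sigma*\omega$ is a simplex, $\sigma$ and $\omega$ are nonempty, and $\gamma\cap P=\sigma*\partial\omega$. Let $a\in\sigma$ and $o\in\operatorname{int}\omega$ be rational points. There is a fin retraction $Q\to P$ given on $\gamma$ by $y\mapsto y-s(y)(o-a)$, with $0\leq s(y)\leq1$.
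\end{lemma}

\begin{proof}
In barycentric coordinates, let $s(y)$ be the minimum of $y_j/o_j$ over the vertices $j$ of $\omega$. Then $y\mapsto(y-s(y)(o-a),\,s(y))$ is a PL homeomorphism from $\gamma$ onto the fin with base $\sigma*\partial\omega$ and height $\varphi(b)=\min\{b_i/a_i:a_i>0\}$. It is the identity on the base.
\end{proof}

\subsection{The space $W_n(P)$}

A \emph{generic sequence} over $P$ is a sequence $P_0=P$, $P_{i+1}=P_i(B_i,\varphi_i)$, such that every pair $(B,\varphi)$ with $B$ contained in some $P_i$ equals $(B_j,\varphi_j)$ for infinitely many $j$. Each stage offers only countably many pairs, so generic sequences exist. The projective limit $W$ is a compact metrizable space containing every $P_i$. The projections $r_i:W\to P_i$ are retractions and converge uniformly to the identity.

We now isolate the properties that characterize $W$.

\begin{definition}
Let $Z$ be a compact metric space. Let $\mathcal F$ be a family of retractions of $Z$, the image of each being given a structure of polyhedron. We call $\mathcal F$ \emph{saturated} if the following hold for every $\rho:Z\to P$ in $\mathcal F$ and every $\eps>0$.
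\begin{enumerate}
\item[(S1)] There are a member $\rho':Z\to Q$ of $\mathcal F$ with fibers of diameter less than $\eps$, such that $P$ is a subpolyhedron of $Q$, and a fin retraction $q:Q\to P$ with $\dist(q\rho',\rho)<\eps$.
\item[(S2)] For every fin retraction $q:Q\to P$, the inclusion $P\subseteq Z$ extends to an identification of the polyhedron $Q$ with the image of some $\rho'\in\mathcal F$ such that $\dist(q\rho',\rho)<\eps$.
\end{enumerate}
\end{definition}

By induction and uniform continuity, it is enough to check (S2) for $Q=P(B,\varphi)$.

\begin{proposition}\label{unique}
Suppose that $\rho_0:Z\to P$ and $\rho'_0:Z'\to P$ belong to saturated families on $Z$ and $Z'$ and have the same polyhedron $P$ as image. Then there is a homeomorphism $Z\to Z'$ which is the identity on $P$.
\end{proposition}

\begin{proof}
We construct polyhedra $P=P_0\subseteq P_1\subseteq\cdots$ embedded in both spaces, fin retractions $q_i:P_{i+1}\to P_i$, and members $\rho_i,\rho'_i$ of the two families with image $P_i$. For $j\leq i$, let $q_{j,i}:P_i\to P_j$ be the composite map.

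For $i\geq1$ we require that the fibers of $\rho_i$ (if $i$ is odd) or of $\rho'_i$ (if $i$ is even) have diameter less than $1/i$. By compactness there is then $\eta_i>0$ such that every map within $\eta_i$ of that retraction has fibers of diameter at most $1/i$. Put $\eta_0=1$.

Suppose that stage $i$ is built. If $i+1$ is odd, apply (S1) to $\rho_i$ to get $P_{i+1}$, $q_i$ and $\rho_{i+1}$. Then apply (S2) to $\rho_i'$ and $q_i$ to get $\rho'_{i+1}$. If $i+1$ is even, exchange the roles of $Z$ and $Z'$. Taking $\eps$ small enough, we ensure that
\[
\dist(q_{j,i+1}\rho_{i+1},\,q_{j,i}\rho_i)<2^{-i-1}\eta_j\qquad\text{for all }j\leq i,
\]
and the same for the $\rho'_i$.

For fixed $j$, the maps $q_{j,i}\rho_i$ converge uniformly to a map $\theta_j:Z\to P_j$ within $\eta_j$ of $\rho_j$. These limits define a continuous map $\theta:Z\to\Lambda=\varprojlim(P_j,q_j)$. It is injective, because the fibers of $\theta_j$ have diameter at most $1/j$ for odd $j$. Each $\theta_j$ is a uniform limit of surjections from a compact space, so it is surjective. Hence $\theta$ has dense image and is a homeomorphism.

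In the same way we get a homeomorphism $\theta':Z'\to\Lambda$. Both send a point of $P$ to the corresponding constant sequence, so $\theta'^{-1}\theta$ is as required.
\end{proof}

\begin{corollary}\label{W}
The limit $W_n(P)$ of a generic sequence over $P$ is independent of the sequence, up to a homeomorphism fixing $P$. It carries a saturated family containing $r_0$. If $P$ and $P'$ are $n$-equivalent, then $W_n(P)$ and $W_n(P')$ are homeomorphic.
\end{corollary}

\begin{proof}
Consider all maps $q\circ r_i$, where $q:P_i\to Q$ is a fin retraction. Property (S1) holds with $\rho'=r_j$ for $j$ large. For (S2), let $B\subseteq Q$ and choose $j\geq i$ with $(B_j,\varphi_j)=(B,\varphi)$. Let $\tilde q:P_j\to Q$ be the composite fin retraction. By \eqref{plus}, the map $\rho'=\tilde q^+r_{j+1}$ has image $Q(B,\varphi)$ and satisfies $\mathrm{pr}\circ\rho'=qr_i$. So the family is saturated, and Proposition \ref{unique} gives the independence.

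A generic sequence over $P(B,\varphi)$, preceded by $P$, is generic over $P$. Thus attaching a fin does not change $W_n(P)$. By Lemma \ref{simplex}, with $\sigma$ a vertex, an elementary expansion is the attachment of a fin.
\end{proof}

\subsection{Cores and equivalence}

A subpolyhedron of $P$ \emph{has no free face} if it is a union of $n$-simplices in which each $(n-1)$-simplex lies on at least two of them. Such a subpolyhedron is a subcomplex of every triangulation of $P$, since a frontier inside an open $n$-simplex would give a free face. So there is a largest one, $\Core(P)$.

Elementary collapses do not change the core. In particular, it is the union of the $n$-simplices that remain after collapsing $n$-simplices through free faces for as long as possible. The polyhedron $P(B,\varphi)$ collapses to $P$, one convex cell at a time from the roof, so it has the same core as $P$.

The third case of the next proposition is Wall's theorem on formal deformations \cite{Wa}. We give the argument because we need it for polyhedra and relative to the core.

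\begin{proposition}\label{wall}
Let $P$ and $P'$ be connected polyhedra and let $g:\Core(P)\to\Core(P')$ be a PL homeomorphism. Then $P$ and $P'$ are $n$-equivalent in each of the following cases:
\begin{enumerate}[(a)]
\item $n=1$;
\item $n=2$ and $\chi(P)=\chi(P')$;
\item $n\geq4$ and $g$ extends to a simple homotopy equivalence $f:P\to P'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify both cores with one polyhedron $C$. If they are empty, let $C$ be a vertex of each. After collapsing $n$-simplices, $P$ and $P'$ are obtained from $C$ by attaching cells of dimension at most $m=n-1$. This proves (a).

We attach cells in the PL category: $Q\cup_\alpha e^j$ is the simplicial mapping cone of a PL map $\alpha:S^{j-1}\to Q$ (see \cite{Wh,Co1}). Call a map an \emph{$n$-deformation} if it is homotopic to the composite of a chain defining an $n$-equivalence. We use the following observation of Whitehead.

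\smallskip
\noindent$(\star)$ \emph{Let $j\leq m$, let $u:Q\to Q'$ be an $n$-deformation, and let $\alpha'$ be homotopic to $u\alpha$. Then the induced equivalence $Q\cup_\alpha e^j\to Q'\cup_{\alpha'}e^j$ is an $n$-deformation.}
\smallskip

Indeed, if $u$ is the identity, take the simplicial mapping cylinder of a PL homotopy $S^{j-1}\times[0,1]\to Q$ and glue a cone on one end of $S^{j-1}\times[0,1]$. We have added cells of dimension at most $j+1\leq n$, and the result collapses to a copy of each of the two mapping cones. If $u$ is an expansion, it commutes with the attachment of the cell. The general case follows by composing and inverting.

\textit{Case} (b). After expansions, $P$ and $P'$ are obtained by attaching edges to the same polyhedron $A$, the union of $C$ and a finite set. They have the same number of edges because $\chi(P)=\chi(P')$. Fix a point $a\in A$, and choose edges of $P$ that form a spanning tree on the components of $A$. By $(\star)$, every other edge can be replaced by a loop at $a$. For each edge of the tree in turn, $(\star)$ lets us move to $a$ the endpoint lying on the side of $a$. We reach a polyhedron with one edge from $a$ to every other component of $A$, and loops at $a$. The same applies to $P'$.

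\textit{Case} (c), \textit{Step 1.} We arrange that $P$ and $P'$ are obtained from the same polyhedron $A$ by attaching $m$-cells, and that $f$ is the identity on $A$.

Suppose that this holds with cells of dimensions $j,\dots,m$, for some $j<m$; we start with $A=C$ and $j=0$. Let $f'$ be a homotopy inverse of $f$ relative to $A$, and make both maps cellular relative to $A$. For each $j$-cell $e$ of $P$, attach to $P'$ a copy of $e$, and then a $(j+1)$-cell along the sphere formed by this copy and $f|_e$. By $(\star)$ this is $n$-equivalent to taking the wedge with a ball. Enlarge $P$ in the same way, using $f'$ and the original $j$-cells of $P'$.

Both polyhedra now contain the union $A_1$ of $A$ and all these $j$-cells. The induced simple homotopy equivalence is homotopic, relative to $A$, to one that is the identity on $A_1$. So we can replace $(A,j)$ by $(A_1,j+1)$.

\textit{Step 2.} Since $m\geq3$, we have $\pi:=\pi_1(A)=\pi_1(P)$. The map $f$ induces an isomorphism $\pi_m(P,A)\to\pi_m(P',A)$ of free $\mathbf Z\pi$-modules, with bases given by the cells. Its matrix represents the torsion of $f$ up to sign, so it is trivial in the Whitehead group \cite{Co2}. Take the wedge of $P$ and $P'$ with enough $m$-balls, adding their boundaries to $A$. The matrix becomes a product of elementary matrices and of diagonal matrices with entries in $\pm\pi$.

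Apply the boundary map to $\pi_{m-1}(A)$. We see that the list $(\alpha_i)$ of attaching maps of $P$ is transformed into that of $P'$ by operations of two kinds. The first multiplies one $\alpha_i$ by an element of $\pm\pi$, which only changes an orientation and a path to the base point. The second replaces $\alpha_i$ by $\alpha_i+\lambda\alpha_l$ with $l\neq i$, and this is homotopic to $\alpha_i$ in the complement of the $i$th cell. By $(\star)$, both operations preserve the $n$-equivalence class.
\end{proof}

\section{Homeomorphism type of $\NL(X,x)$ and $V^{\an}$}\label{homeotype}

We return to the notation of Section \ref{valuations}. Our aim is to find a saturated family on $Z$.

In the situation of Lemma \ref{blowup}(b), call a set $\mathcal T$ of strata of $L$ \emph{upward closed} if, together with $T$, it contains every stratum of $L$ containing $T$. Put $\Delta_{\mathcal T}=\Delta\cup\bigcup_{T\in\mathcal T}\gamma_T$. We allow $\mathcal T=\emptyset$.

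\begin{lemma}\label{approx}
For every upward closed set $\mathcal T$ and every $\eps>0$, there is a fin retraction $q:\Delta'\to\Delta_{\mathcal T}$ with $\dist(pq,p)<\eps$.
\end{lemma}

\begin{proof}
Remove the simplices $\gamma_T$ with $T\notin\mathcal T$ one at a time, smaller strata first. At each step use Lemma \ref{simplex}, with $a=p(v_F)$ and with $o\in\operatorname{int}\omega_T$ close to $v_F$. The map $p$ is affine on $\gamma_T$, and $p(o)$ is close to $p(v_F)=p(a)$. So a translation by $s(o-a)$ with $0\leq s\leq1$ changes $p$ as little as we wish. The finitely many errors add up to less than $\eps$.
\end{proof}

The next lemma is the geometric heart of the proof. We write $\lambda_e$ for the barycentric coordinate of a vertex $e$.

\begin{lemma}\label{tent}
Let $\X$ be a modification and $\Delta=\Delta_\X$. Let $B$ be a subcomplex of $\Delta$ which is simplicial and of dimension at most $n-1$, and let $e$ be a vertex of $B$. There are an admissible blowing-up $\X'\to\X$ and an upward closed set $\mathcal T$ such that:
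\begin{enumerate}[(i)]
\item $\Delta_{\mathcal T}$ is PL homeomorphic to $\Delta(B,\lambda_e)$ relative to $\Delta$, and $p$ corresponds to $\mathrm{pr}$;
\item the roof is a subcomplex of $\Delta'$, which $p$ maps isomorphically onto $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be the component of $D$ corresponding to $e$. It is a smooth projective variety of dimension $n$. Let $L$ be a general hyperplane section of $E$ if $n\geq2$, and a general point of $E$ if $n=1$. By Bertini's theorems, $L$ is transverse to the strata contained in $E$, it meets those of positive dimension, and its intersection with those of dimension at least two is connected. So $L$ is an admissible center and is not a stratum. We have $\sigma=\{e\}$ and $p(v_F)=e$.

Let $\beta$ be a simplex of $B$ containing $e$. Its stratum $S_\beta\subseteq E$ has dimension $n-\dim\beta\geq1$. Choose a component $T_\beta$ of $L\cap S_\beta$. If $\beta'$ is a proper face of $\beta$ containing $e$, then $\dim S_{\beta'}\geq2$. Hence $T_{\beta'}$ is all of $L\cap S_{\beta'}$, and it contains $T_\beta$. It follows that the set $\mathcal T$ of all the $T_\beta$ is upward closed.

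The simplices $\gamma_{T_\beta}=v_F*\beta$ therefore form a cone with apex $v_F$ over the closed star of $e$ in $B$. The map $y\mapsto(p(y),\lambda_{v_F}(y))$ identifies this cone with the region under the graph of $\lambda_e$ over that star. This proves (i). The roof is obtained from $B$ by replacing each $\beta$ containing $e$ by the face of $\gamma_{T_\beta}$ opposite to $e$, which proves (ii).
\end{proof}

Because of (ii), the construction can be repeated on the roof. Filling the region under a graph one vertex at a time in this way is known as tent pitching in numerical analysis \cite{US}.

\begin{proposition}\label{saturated}
The maps $q\circ r_\X$, where $\X$ is a modification and $q:\Delta_\X\to P$ is a fin retraction, form a saturated family on $Z$.
\end{proposition}

\begin{proof}
Fix such a map $\rho=qr_\X$, and let $\eps>0$.

\textit{Property} (S1). Take $\X'\to\X$ as in Lemma \ref{small}. The map $\Delta_{\X'}\to\Delta_\X$ is a composition of maps $p$ as in Lemma \ref{blowup}. Each of them is the identity or, by Lemma \ref{approx} with $\mathcal T=\emptyset$, a uniform limit of fin retractions. So their composition is a uniform limit of fin retractions. Composing a good approximation with $q$ gives (S1) with $\rho'=r_{\X'}$.

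\textit{Property} (S2). Let $P(B,\varphi)$ be given. Blowing up strata changes neither the polyhedron $\Delta_\X$ nor $r_\X$. By Lemma \ref{subdivide}, we may thus assume that $B$ is a simplicial subcomplex and that $\varphi=\sum_{l=1}^mc_l\lambda_{e_l}$, with $c_l>0$ rational. Put
\[
P^l=P\big(B,\;c_1\lambda_{e_1}+\dots+c_l\lambda_{e_l}\big),\qquad 0\leq l\leq m,
\]
and let $B^l$ be the roof, triangulated as a copy of $B$. Up to a rescaling of heights, $P^l=P^{l-1}(B^{l-1},\lambda_{e_l})$. Let $\mathrm{pr}_l:P^l\to P^{l-1}$ be the projection.

Starting from $\X^0=\X$ and $q^0=q$, we construct modifications $\X^l$, compatible embeddings $P^l\subseteq\Delta_{\X^l}$ in which $B^l$ is a subcomplex, and fin retractions $q^l:\Delta_{\X^l}\to P^l$. Apply Lemma \ref{tent} to $\X^{l-1}$, $B^{l-1}$ and $e_l$. We obtain $\X^l$ and inclusions
\[
P^l\subseteq\Delta_{\X^{l-1}}(B^{l-1},\lambda_{e_l})=\Delta_{\mathcal T}\subseteq\Delta_{\X^l},
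\]
and $B^l$ is a subcomplex. Lemma \ref{approx} gives a fin retraction $q':\Delta_{\X^l}\to\Delta_{\mathcal T}$ with $pq'$ as close to $p$ as we like. Set $q^l=(q^{l-1})^+\circ q'$. By \eqref{plus},
\[
\mathrm{pr}_l\,q^l\,r_{\X^l}=q^{l-1}\,p\,q'\,r_{\X^l},
\]
and this is arbitrarily close to $q^{l-1}p\,r_{\X^l}=q^{l-1}r_{\X^{l-1}}$.

The projections $P^{l-1}\to P$ are uniformly continuous. So if the error is small enough at each of the $m$ steps, the map $\rho'=q^mr_{\X^m}$ satisfies $\dist(\mathrm{pr}\circ\rho',\rho)<\eps$. Its image is $P^m=P(B,\varphi)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition \ref{saturated} and Corollary \ref{W}, both $r_{\X_0}:Z\to\Delta$ and $r_0:W_n(\Delta)\to\Delta$ belong to saturated families. Proposition \ref{unique} applies.
\end{proof}

In the next two corollaries, $k$ is countable, algebraically closed and of characteristic zero.

\begin{corollary}\label{standard}
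The following spaces are homeomorphic to $W_n$:
\begin{enumerate}[(a)]
\item $\NL(X,x)$, where $\dim X=n+1$ and $x$ is a regular point, the vertex of a normal cone over a smooth projective variety, or an isolated log terminal singularity;
\item $V^{\an}$, where $V$ is connected of dimension $n$ and has a smooth projective model over $k[[t]]$.
\end{enumerate}
\end{corollary}

\begin{proof}
Except in the log terminal case, we may take $\Delta$ to be a point. In that case choose a good resolution which is a composition of blowing-ups centered over $x$. Its exceptional set supports a relatively ample divisor. For such a resolution of a log terminal point, the dual complex is collapsible by \cite[Corollary 16]{Ko2}, which refines \cite[Theorem 2]{dFKX}. Now apply Theorem A and Corollary \ref{W}.
\end{proof}

\begin{corollary}\label{birational}
Birational smooth connected projective varieties over $k(\!(t)\!)$ have homeomorphic Berkovich spaces.
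\end{corollary}

\begin{proof}
By weak factorization \cite{AKMW}, it suffices to compare $V$ with its blowing-up $V'$ along a smooth center. By embedded resolution \cite{Hi,Te}, there is a projective snc model of $V$ in which the closure of the center is regular and has simple normal crossings with the closed fiber. This closure is horizontal, hence transverse to all strata. Blowing it up gives an snc model of $V'$ whose strata are blowing-ups of the old ones. The two dual complexes coincide, and Theorem A applies.
\end{proof}

\section{Classification}\label{classification}

\subsection{The core of $W_n(P)$}

Let $W=W_n(P)$ and $W'=W_n(P')$ be the limits of generic sequences $(P_i)$ and $(P_i')$, with projections $r_i$ and $r_i'$. As limits of polyhedra of dimension at most $n$, they have covering dimension at most $n$. A \emph{subpolyhedron} of $W$ is a subpolyhedron of some $P_i$.

Let $\mathcal Q$ be the Hilbert cube. We use the following theorems of West, Chapman and Brown, see \cite{Ch,Br,vM}. The product of a polyhedron with $\mathcal Q$ is a $\mathcal Q$-manifold. A cell-like map between compact $\mathcal Q$-manifolds is a \emph{near-homeomorphism}, that is, a uniform limit of homeomorphisms. If the bonding maps of a sequence of compact metric spaces are near-homeomorphisms, so are the projections from the limit. Finally, a map $f$ of polyhedra is a simple homotopy equivalence if and only if $f\times\mathrm{id}_{\mathcal Q}$ is homotopic to a homeomorphism.

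\begin{lemma}\label{simple}
The space $W$ is an absolute neighborhood retract. For any homeomorphism $h:W\to W'$, the map $f=r_0'\circ h|_P:P\to P'$ is a simple homotopy equivalence.
\end{lemma}

\begin{proof}
The fibers of $P_{i+1}\to P_i$ are points or segments. Hence $r_0\times\mathrm{id}:W\times\mathcal Q\to P\times\mathcal Q$ is a near-homeomorphism. This gives the first assertion, and it shows that $r_0\times\mathrm{id}$ is homotopic to a homeomorphism $\theta$. The inclusion of $P\times\mathcal Q$ is a section of $r_0\times\mathrm{id}$, so it is homotopic to $\theta^{-1}$. With the same notation for $W'$, the map $f\times\mathrm{id}$ is homotopic to the homeomorphism $\theta'(h\times\mathrm{id})\theta^{-1}$.
\end{proof}

\begin{lemma}\label{ball}
Let $e:\mathbf B\to W'$ be an embedding of the closed $n$-ball, and let $K$ be a compact subset of its interior. Then $e(K)\subseteq P'_i$ for $i$ large.
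\end{lemma}

\begin{proof}
Choose a closed neighborhood $N$ of $e(\partial\mathbf B)$ disjoint from $e(K)$. Close maps into a compact absolute neighborhood retract are joined by small homotopies. So for $i$ large there is a homotopy from $e$ to $r'_ie$ that keeps $\partial\mathbf B$ inside $N$.

Suppose that $e(K)\not\subseteq P'_i$. There is then a small open ball $U$ in the interior of $\mathbf B$ such that $e(U)$ misses $N\cup P_i'$. Map the closed set $e(\mathbf B)\cup N\cup P'_i$ to $S^n=\overline U/\partial U$ by sending the complement of $e(U)$ to the base point $*$. Since $\dim W'\leq n$, this extends to a map $g:W'\to S^n$. The map of pairs $ge:(\mathbf B,\partial\mathbf B)\to(S^n,*)$ has degree $\pm1$. But it is homotopic to $gr'_ie$, which is constant.
\end{proof}

\begin{proposition}\label{core}
Every topological embedding $h:W\to W'$ maps subpolyhedra onto subpolyhedra, and maps $\Core(P)$ into $\Core(P')$.
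\end{proposition}

\begin{proof}
By attaching fins of constant height, we see that for $m\leq n$ every subpolyhedron of $W$ of dimension at most $m$ is covered by finitely many $m$-simplices of $W$.

\textit{Step 1: the image of a subpolyhedron of dimension at most $m$ lies in a subpolyhedron of dimension at most $m$.} We use descending induction on $m$. An $n$-simplex $\sigma$ of $W$, together with a fin of height one on $\partial\sigma$, is an $n$-ball containing $\sigma$ in its interior. Thus Lemma \ref{ball} gives the case $m=n$.

Assume the statement for some $m\geq1$, and let $\tau$ be an $(m-1)$-simplex. Three fins of height one on $\tau$ form a subpolyhedron of dimension $m$. Its image lies in a complex $Q$ of dimension at most $m$. By invariance of domain, no neighborhood of an interior point of $\tau$ in these three fins embeds in $\mathbf R^m$. So $h(\operatorname{int}\tau)$ misses the open $m$-simplices of $Q$. Taking closures, $h(\tau)$ lies in the $(m-1)$-skeleton of $Q$.

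\textit{Step 2: the image of an $m$-simplex $\sigma$ is a subpolyhedron.} By Step 1, $h(\sigma)$ lies in a complex $Q$ of dimension $m$ whose $(m-1)$-skeleton contains $h(\partial\sigma)$. The intersection of $h(\sigma)$ with an open $m$-simplex of $Q$ is closed in that simplex, and it is open by invariance of domain. The part of $h(\sigma)$ in the $(m-1)$-skeleton is nowhere dense in $h(\sigma)$, for dimension reasons. Hence $h(\sigma)$ is a union of closed $m$-simplices of $Q$.

\textit{Step 3: cores.} The set $C=h(\Core(P))$ is a union of $n$-simplices in some $P'_i$. Every point of $\Core(P)$ outside its $(n-2)$-skeleton lies in a subset of $\Core(P)$ homeomorphic to $\mathbf R^n$. Interior points of a free face of $C$ would not have this property in $C$, and they would form a set of dimension $n-1$. So $C$ has no free face, and $C\subseteq\Core(P'_i)=\Core(P')$.
\end{proof}

Following \cite{dF}, we call a space \emph{self-homeomorphic} if each of its nonempty open subsets contains a copy of it.

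\begin{corollary}\label{self}
Under the hypotheses of Theorem A, the space $\NL(X,x)$ is self-homeomorphic if and only if $\Core(\Delta)$ is empty.
\end{corollary}

\begin{proof}
We work with $W=W_n(P)$ for $P=\Delta$. If the core is nonempty, Proposition \ref{core} shows that the nonempty open set $W\setminus P$ contains no copy of $W$.

For the converse, let $Q$ be a subpolyhedron of $P_i$. Among the later fins, retain those whose base lies in the union of $Q$ and the fins already retained. They form a generic sequence over $Q$, so $W_n(Q)$ embeds in $r_i^{-1}(Q)$. Every nonempty open subset of $W$ contains a fiber of some $r_i$ over a rational point, and hence a copy of $W_n$.

If the core is empty, $P$ collapses to a polyhedron $B$ with $\dim B\leq n-1$. Then $W\cong W_n(B)$ embeds in $W_n(\mathrm{cone}(B))\cong W_n$.
\end{proof}

\subsection{Proof of Theorem B}

One more lemma is needed, for the last assertion of the theorem only.

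\begin{lemma}\label{PL}
Assume that every closed PL manifold homotopy equivalent to $S^4$ is a PL sphere. Let $h:C\to C'$ be a homeomorphism of polyhedra such that $h$ and $h^{-1}$ map subpolyhedra onto subpolyhedra. Then $h$ is homotopic to a PL homeomorphism.
\end{lemma}

\begin{proof}
It suffices to show that $h(\sigma)$ is a PL ball for every simplex $\sigma$ of $C$. Indeed, coning and induction on the dimension then give a PL homeomorphism mapping each $\sigma$ onto $h(\sigma)$. It is homotopic to $h$ because these sets are contractible.

Let $m=\dim\sigma\geq1$. Coning off the boundaries, extend $h$ to a homeomorphism $H$ from the PL sphere $S=\sigma\cup\mathrm{cone}(\partial\sigma)$ to the complex $S'=h(\sigma)\cup\mathrm{cone}(h(\partial\sigma))$. Let $\tau$ be a $j$-simplex of $S'$. Then $H^{-1}(\tau)$ is a $j$-dimensional subpolyhedron of $S$. So it is a flat $j$-plane near some point of $H^{-1}(\operatorname{int}\tau)$. Comparing the complements of $\tau$ and $H^{-1}(\tau)$ in small neighborhoods of this point, we see that the link of $\tau$ is homotopy equivalent to $S^{m-j-1}$.

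The PL Poincar\'e conjecture is a theorem outside dimension four. By descending induction on $j$, every link is therefore a closed PL manifold, and then a PL sphere. For the same reason $S'$ is a PL sphere. The set $h(\sigma)$ is the closed complement of the star of the cone point, so it is a PL ball by Newman's theorem \cite[Corollary 3.13]{RS}.
\end{proof}

By Theorem A we may replace the two links by $W_n(\Delta)$ and $W_n(\Delta')$.

\begin{proof}[Proof of $(1)\Rightarrow(2)$]
This is Corollary \ref{W}.
\end{proof}

\begin{proof}[Proof of $(2)\Rightarrow(3)$]
Let $h$ be a homeomorphism. By Lemma \ref{simple}, $f=r_0'\circ h|_\Delta$ is a simple homotopy equivalence. Proposition \ref{core}, applied to $h$ and $h^{-1}$, gives $h(\Core(\Delta))=\Core(\Delta')$. Since $r'_0$ is the identity on $\Delta'$, the maps $f$ and $h$ agree on the core.
\end{proof}

\begin{proof}[Proof of the converse assertions]
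Suppose that $d\leq3$. Homeomorphic polyhedra of dimension at most two are PL homeomorphic \cite{Pap}. So if the cores are homeomorphic, and if in addition $\chi(\Delta)=\chi(\Delta')$ when $d=3$, then (1) holds by Proposition \ref{wall}(a) and (b). These conditions follow from (3).

Suppose that $d\geq5$. If (3) holds with a PL homeomorphism of the cores, Proposition \ref{wall}(c) gives (1). This includes the case of empty cores.

Finally, assume (2) and the four-dimensional PL Poincar\'e conjecture. By Proposition \ref{core} and Lemma \ref{PL}, the restriction to the core of the map $f$ above is homotopic to a PL homeomorphism $g$ onto $\Core(\Delta')$. By homotopy extension, $g$ extends to a simple homotopy equivalence. Proposition \ref{wall}(c) applies again.
\end{proof}

\begin{example}
The dunce hat $\Delta$ is a contractible complex of dimension two with no free edge. If it is the dual complex of a threefold singularity (see \cite[Theorem 2]{Ko1} for the realization of dual complexes), then the link is contractible but not homeomorphic to that of a regular point. For $n\geq3$, on the other hand, $W_n(\Delta)\cong W_n$, because $\Delta\times[0,1]$ is collapsible \cite{Ze}. Similarly, connected graphs with the same first Betti number are $2$-equivalent. So the distinction that \cite{dF} draws between homotopy equivalent graphs disappears for threefolds.
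\end{example}

\begin{remark}\label{AC}
Proposition \ref{wall} leaves out $n=3$. For a contractible complex of dimension two, being $3$-equivalent to a point is the content of the stable Andrews--Curtis conjecture. If that conjecture holds, every fourfold singularity as in Theorem A with such a dual complex has link $W_3$. We do not know whether $W_3(P)\cong W_3(P')$ forces $P$ and $P'$ to be $3$-equivalent.
\end{remark}

In the proof of Theorem A, the characteristic matters only through Lemma \ref{small}. This suggests the following question, whose answer for $n=1$ is positive by \cite{HLP}.

\begin{question}
Is the Berkovich space of $\mathbf P^n$ over $\mathbf C_p$ homeomorphic to $W_n$ for all $n$ and $p$?
\end{question}

\end{document}
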